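# Estimating bounded polynomials, and a logarithmic versus linear quantum speedup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Aaronson and Ambainis. First, every bounded degree-$d$ polynomial on $\{\pm1\}^n$ can be estimated to within $\varepsilon$, at every input, with $O(\varepsilon^{-2/d}n^{1-1/d})$ randomized queries. The constant is absolute, and two rounds of queries suffice. Second, some partial Boolean function has quantum query complexity $O(\log n)$ and randomized query complexity $\Omega(n)$. The first result shows that the logarithm in the second is optimal. The estimation algorithm adapts the reweighted random sparsification that Dey, Molinaro and Wang used for sparse PCA.

## 1. Introduction

For a partial Boolean function $F$ on $\{\pm1\}^n$, let $R(F)$ and $Q(F)$ be its worst-case randomized and quantum query complexities, with error $1/3$. Buhrman, Fortnow, Newman and Röhrig [BFNR] asked how far apart these can be. Aaronson and Ambainis [AA, §1.1] made two conjectures about this question.

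- **Conjecture A.** Every degree-$d$ polynomial $f:\{\pm1\}^n\to[-1,1]$ can be estimated with $O(n^{1-1/d})$ randomized queries.
- **Conjecture B.** A gap of $O(\log n)$ quantum versus $\widetilde\Omega(n)$ randomized queries is possible.

Conjecture A concerns every input. It is different from the same authors' conjecture on influential variables, which gives simulation on most inputs.

### Previous results

**Upper bounds.** Aaronson and Ambainis claimed Conjecture A for block-multilinear polynomials, and O'Donnell and Zhao [OZ] reduced the general case to that one. In 2021 the block-multilinear proof was found to be flawed [AABCD]. That note recovers the bound for one-query quantum algorithms, which by [AAIKS] covers degree 2.

Bravyi, Gosset, Grier and Schaeffer [BGGS] showed that the acceptance probability of a $q$-query quantum algorithm can be estimated with
$$O\big(q\,\varepsilon^{-1/q}n^{1-1/(2q)}\big)$$
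queries, made in $2q$ rounds. Their proof writes the polynomial as a product of contractions and oracle calls. General bounded polynomials have no such representation, even up to a constant factor [ABP]. To my knowledge, Conjecture A remained open for every $d\ge3$.

**Lower bounds.** Following [AA] and Tal [Tal], Bansal and Sinha [BS] and Sherstov, Storozhenko and Wu [SSW] proved nearly matching lower bounds for constant $q$. Their quantum advantage is exponentially small in the number of queries. Specifically, [BS] gives a function on $kN$ bits with
$$Q=O(k2^{10k}),\qquad R=\Omega\big(k^{-29}(N/\log (kN))^{1-1/k}\big).$$
This is still the bound used in recent work [HLYZ, Ye]. For polylogarithmic $Q$ it gives only $R\ge n^{1-O(1/\log\log n)}$. To reach $R=\widetilde\Omega(n)$ it uses $n^{\Theta(1/\log\log n)}$ quantum queries.

### New results

Throughout, $c$ and $C$ denote positive absolute constants.

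**Theorem 1.** Let $f:\{\pm1\}^n\to[-1,1]$ have degree at most $d$, where $d\ge1$, and let $0<\varepsilon\le1$. There is a randomized algorithm that makes at most
$$C\varepsilon^{-2/d}n^{1-1/d}$$
queries, in two nonadaptive rounds, and on every input $x$ estimates $f(x)$ to within $\varepsilon$ with probability at least $4/5$.

This proves Conjecture A. Acceptance probabilities of $q$-query quantum algorithms have degree at most $2q$ [BBCMW]. So Theorem 1 also improves [BGGS], removing the factor $q$ and reducing the number of rounds to two. For fixed $d$ and small constant $\varepsilon$, the bound is tight up to a logarithmic factor by [BS]. One round is not enough when $d\ge3$ (Proposition 8).

**Theorem 2.** For all integers $n,q\ge1$ there is a partial Boolean function $F$ on $n$ bits with
$$Q(F)\le q,\qquad R(F)\ge c\,n^{1-C/q}.$$
In particular, some $F$ has $Q(F)=O(\log n)$ and $R(F)=\Omega(n)$.

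This proves Conjecture B, with no logarithmic loss in the classical bound.

Let $\widetilde{\deg}(F)$ be the least degree of a polynomial that takes values in $[0,1]$ on the whole cube and is within $1/3$ of $F$ on its domain.

**Corollary 3.** For every sufficiently small fixed $\beta>0$, the least value of $Q(F)$ among partial functions on $n$ bits with $R(F)\ge\beta n$ is $\Theta(\log n)$. The same holds for $\widetilde{\deg}(F)$.

**Corollary 4.** For infinitely many $M$, there is a partial two-party function with $M$ bits per party whose quantum communication complexity is $O(\log^2M)$ and whose randomized communication complexity is $\Omega(M)$.

For comparison, [BGGS] gives the lower bound $\Omega(\log n/\log\log n)$ for $Q$ in Corollary 3. The communication separations in [SSW] have classical lower bounds $M^{1-\epsilon}$ and $M^{1-o(1)}$.

### The idea taken from sparse PCA

Dey, Molinaro and Wang [DMW] sparsify a matrix of bounded $\ell_2\to\ell_1$ norm by keeping row $i$ with probability $p_i$ and rescaling it by $1/p_i$. Their $p_i$ mixes the Pietsch–Grothendieck weight of the row with its normalized length. The principle is that a bound on an $\ell_1$-valued map yields a density in which the map is bounded in $\ell_2$. Sampling from that density then has small variance.

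We sparsify the input $x$ in this way. Our $\ell_1$-valued map is the gradient $\nabla f$. For $d=2$ it is affine, and Pietsch–Grothendieck factorization supplies one density for all inputs. For $d\ge3$, Proposition 8 shows that no fixed density can work.

We therefore replace the factorization theorem by a local version, Lemma 5. Its weights are the row lengths of the matrix of Taylor coefficients of $\nabla f$ at $x$. These depend on the unknown input. The main new step, Lemma 7, shows that one uniform sample gives an adequate substitute for them.

Theorem 2 is proved by a separate argument in Section 3.

## 2. Proof of Theorem 1

Identify $f$ with its multilinear extension to $\mathbb C^n$. Then $|f|\le1$ on $[-1,1]^n$. We may assume that $f$ is not constant.

For a multilinear polynomial $h$, a point $y\in\mathbb C^n$ and $v>0$, define
$$\|h\|_{y,v}^2=\sum_{S\subseteq[n]}v^{|S|}\,|\partial_Sh(y)|^2,\qquad \partial_S=\prod_{i\in S}\partial_i .$$
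This is positive whenever $h\ne0$, and it is nondecreasing in $v$.

Let $Z_1,\dots,Z_n$ be independent complex random variables with mean zero and $\mathbb E|Z_i|^2=s_i$. The products $\prod_{i\in S}Z_i$ are orthogonal, so Taylor's formula gives
$$\mathbb E\,h(y+Z)=h(y),\qquad \mathbb E|h(y+Z)|^2=\sum_S|\partial_Sh(y)|^2\prod_{i\in S}s_i. \tag{1}$$
Suppose that every $s_i\le s$. Applying (1) to each $\partial_Sh$ and using the binomial theorem gives
$$\mathbb E\|h\|_{y+Z,v}^2\le\|h\|_{y,v+s}^2. \tag{2}$$

Our weights are
$$a_i(y,v)=\|\partial_if\|_{y,v},\qquad A(y,v)=\sum_{i=1}^na_i(y,v).$$

### 2.1 The total weight does not depend on $n$

The next lemma follows the pattern of Littlewood's mixed-norm inequality. We use three classical facts. If $g$ is a real univariate polynomial of degree at most $k$ with $|g|\le1$ on $[-1,1]$, then:

- $|g'(0)|\le k$ (Bernstein);
- $|g(\tau)|\le(2\tau)^k$ for $\tau\ge1$ (Chebyshev).

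Third, a real polynomial $g$ of degree at most $k$ in uniform random signs satisfies $\|g\|_2\le3^k\|g\|_1$. This follows from Hölder's inequality and Bonami's inequality $\|g\|_4\le3^{k/2}\|g\|_2$ [OD, Ch. 9].

**Lemma 5.** For $x\in\{\pm1\}^n$ and $v\ge1$,
$$A(x,v)\le 2d\,(24\sqrt v)^{d-1}.$$

*Proof.* Let $s\in\{\pm1\}^n$ and $u\in[-\frac12,\frac12]^n$. Bernstein's inequality for $\tau\mapsto f(u+\tau s/2)$ gives $|\langle s,\nabla f(u)\rangle|\le2d$.

Hence $\tau\mapsto\langle s,\nabla f(\tau u)\rangle$ is bounded by $2d$ on $[-1,1]$. It has degree at most $d-1$. Apply Chebyshev's bound at $\tau=4\sqrt v$ and maximize over $s$. This gives
$$\|\nabla f(y)\|_1\le2d\,(8\sqrt v)^{d-1}\qquad\text{for real }y\text{ with }\|y\|_\infty\le2\sqrt v .$$

Let $\sigma$ be uniform in $\{\pm1\}^n$. By (1) and the third fact,
$$a_i(x,v)=\big(\mathbb E|\partial_if(x+\sqrt v\sigma)|^2\big)^{1/2}\le3^{d-1}\,\mathbb E|\partial_if(x+\sqrt v\sigma)|.$$
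Sum over $i$, and use $\|x+\sqrt v\sigma\|_\infty\le2\sqrt v$. ∎

### 2.2 A uniform sample does not underestimate the weights

Fix $0<p\le1$, and put $v=1/p$ and $K=10^5$. Let $\xi$ be Bernoulli$(p)$. Independently, let $\zeta$ be uniform on the complex disc $|\zeta-1|\le1$. Put
$$Z=v\xi\zeta-1.$$
Then $\mathbb EZ=0$, $\mathbb E|Z|^2=\frac32v-1\le2v$, and $|Z|\le2v$.

The factor $\zeta$ makes near-cancellation unlikely. We take it complex because $1/|z|$ is locally integrable in the plane.

**Lemma 6.** For all $b\in\mathbb C$ and $r\ge0$,
$$\mathbb E\big(|b+Z|^2+r^2+Kv\big)^{-1/2}\le\big(|b|^2+r^2+v\big)^{-1/2}.$$

*Proof.* Write $H=|b+Z|^2+r^2+Kv$ and $D=|b|^2+r^2+v$. If $D\le Kv$, then $H\ge D$ and we are done. So assume that $\theta:=v/D<1/K$. Put
$$u=\frac{2\operatorname{Re}(\bar bZ)+300v}{D}.$$
Then $H/D\ge1+u$, and
$$\mathbb Eu=300\theta,\qquad \mathbb Eu^2\le8\theta+(300\theta)^2\le9\theta .$$

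We claim that
$$\sqrt{D/H}\le1-\frac u2+2u^2+\sqrt{D/H}\;\mathbf 1[H<D/4]. \tag{3}$$
There are three cases.

- If $H<D/4$, then (3) holds because $1-u/2+2u^2>0$.
- If $H\ge D/4$ and $u<-3/4$, then $\sqrt{D/H}\le2\le1-u/2+2u^2$.
- If $u\ge-3/4$, put $s=\sqrt{1+u}\ge1/2$. Then $\sqrt{D/H}\le1/s$, and
$$\frac1s-1+\frac u2=\frac{s+2}{2s(s+1)^2}\,u^2\le2u^2 .$$

It remains to bound the last term of (3). The triangle inequality gives $\sqrt D\le\sqrt H+|Z|$. So $H<D/4$ implies $|Z|>\sqrt D/2>1$. This forces $\xi=1$ and $\sqrt D<4v$. In particular, the last term vanishes unless $D<16v^2$.

Suppose that $D<16v^2$. Given $\xi=1$, the variable $b+Z$ is uniform on a disc of radius $v$. The mean of $1/|z|$ over such a disc is largest when the disc is centred at $0$, where it equals $2/v$. Therefore
$$\mathbb E\Big[\sqrt{D/H}\;\mathbf 1[H<D/4]\Big]\le4v\cdot p\cdot\frac2v=\frac8v\le128\,\theta .$$
Taking expectations in (3) gives $\mathbb E\sqrt{D/H}\le1-150\theta+18\theta+128\theta\le1$. ∎

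Take independent copies $(\xi_i,\zeta_i,Z_i)$ of these variables. For $x\in\{\pm1\}^n$, put
$$Y_i=v\xi_i\zeta_ix_i=x_i+x_iZ_i. \tag{4}$$
We now tensorize Lemma 6, as is done in proofs of reverse hypercontractivity.

**Lemma 7.** For every nonzero multilinear polynomial $h$,
$$\mathbb E\,\frac1{\|h\|_{Y,Kv}}\le\frac1{\|h\|_{x,v}}.$$

*Proof.* For $0\le j\le n$ define
$$Y^{(j)}=(Y_1,\dots,Y_j,x_{j+1},\dots,x_n),\qquad \lambda_j(S)=v^{|S|}K^{|S\cap[j]|},$$
$$M_j^2=\sum_S\lambda_j(S)\,|\partial_Sh(Y^{(j)})|^2 .$$
Every $M_j$ is positive. Also $M_0=\|h\|_{x,v}$ and $M_n=\|h\|_{Y,Kv}$.

Condition on $Y_1,\dots,Y_{j-1}$. Define two vectors, indexed by the sets $S\not\ni j$:
$$h_0=\Big(\sqrt{\lambda_j(S)}\,\partial_Sh(Y^{(j-1)})\Big)_S,\qquad h_1=\Big(x_j\sqrt{\lambda_j(S)}\,\partial_S\partial_jh(Y^{(j-1)})\Big)_S .$$
By multilinearity,
$$M_{j-1}^2=\|h_0\|^2+v\|h_1\|^2,\qquad M_j^2=\|h_0+Z_jh_1\|^2+Kv\|h_1\|^2 .$$

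If $h_1=0$, then $M_j=M_{j-1}$. Otherwise write $h_0=bh_1+h^\perp$ with $h^\perp$ orthogonal to $h_1$, and apply Lemma 6 with $r=\|h^\perp\|/\|h_1\|$. In both cases
$$\mathbb E[M_j^{-1}\mid Y_1,\dots,Y_{j-1}]\le M_{j-1}^{-1}.$$
Iterating over $j$ proves the lemma. ∎

### 2.3 The algorithm

**Round 1.** Query $x_i$ whenever $\xi_i=1$. This determines the vector $Y$ of (4). Compute
$$w_i=a_i(Y,Kv),\qquad W=\sum_iw_i>0.$$

**Round 2.** With fresh randomness, query each $x_i$ independently with probability
$$p_i=\min\Big\{1,\;p+pn\frac{w_i}{W}\Big\}.$$
Put $X_i=x_i/p_i$ if $x_i$ is queried in this round, and $X_i=0$ otherwise. Output $f(X)$.

The expected number of queries is at most $3pn$.

To bound the error, condition on Round 1. The $X_i$ are independent, with means $x_i$ and variances $s_i=1/p_i-1\le v$. Let $I=\{i:\partial_if\not\equiv0\}$. For $i\in I$ we have $w_i>0$ and $s_i\le W/(pnw_i)$. By (1),
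$$\begin{aligned}
\mathbb E\big[|f(X)-f(x)|^2\mid Y\big]
&=\sum_{S\ne\emptyset}|\partial_Sf(x)|^2\prod_{j\in S}s_j\\
&\le\sum_{i\in I}s_i\sum_{S\ni i}v^{|S|-1}|\partial_Sf(x)|^2
\;\le\;\frac{W\,\Sigma}{pn},
\end{aligned}$$
where
$$\Sigma=\sum_{i\in I}\frac{a_i(x,v)^2}{w_i}.$$

Lemma 7, applied to each $\partial_if$ with $i\in I$, gives $\mathbb E\Sigma\le A(x,v)$. Inequality (2) and Jensen's inequality give $\mathbb EW\le A(x,(K+2)v)$. Now use Cauchy–Schwarz, Lemma 5 and $2d\le2^d$:
$$\mathbb E|f(X)-f(x)|\le\sqrt{\frac{\mathbb EW\;\mathbb E\Sigma}{pn}}\le\frac{A(x,(K+2)v)}{\sqrt{pn}}\le\frac{(C_0/p)^{d/2}}{\sqrt n},$$
where $C_0=2304(K+2)$.

Choose
$$p=C_0\Big(\frac{100}{\varepsilon^2n}\Big)^{1/d}.$$
If this exceeds $1$, read the whole input, at cost $n\le pn$. Otherwise the expected error is at most $\varepsilon/10$. Abort the algorithm if it would make more than $30pn$ queries. By Markov's inequality, an abort and an error above $\varepsilon$ each have probability at most $1/10$. Finally, $30pn\le3000\,C_0\,\varepsilon^{-2/d}n^{1-1/d}$. This proves Theorem 1. ∎

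### 2.4 Two rounds are necessary

The following example uses Hadamard-code addressing, as in [AdW].

**Proposition 8.** For $n=3\cdot2^m$, there is a cubic polynomial bounded by $1$ whose nonadaptive estimation to within $1/2$, with success probability $2/3$, requires at least $n/9$ queries.

*Proof.* Let $M=2^m$ and let $x,y,z\in\{\pm1\}^{\mathbb F_2^m}$. Put
$$f(x,y,z)=\sum_ix_i\,\hat y(i)\hat z(i),\qquad \hat y(i)=\frac1M\sum_j(-1)^{i\cdot j}y_j .$$
Cauchy–Schwarz and Parseval give $|f|\le1$.

Choose $x$ and $i$ uniformly, and let $y_j=z_j=(-1)^{i\cdot j}$. Then $f=x_i$. A nonadaptive algorithm with $T$ queries reads $x_i$ with probability at most $T/M$. So it succeeds with probability at most $\frac12+\frac T{2M}$, which forces $T\ge M/3$. ∎

## 3. Proof of Theorem 2

We use a variant of $k$-fold Forrelation [AA]. As in Tal's Rorrelation [Tal], the matrices are random orthogonal matrices. We choose them independently for each layer.

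Let $\psi_0=N^{-1/2}(1,\dots,1)$ and let $U_1,\dots,U_k\in SO(N)$. For an input $x=(x^1,\dots,x^k)\in(\{\pm1\}^N)^k$, define
$$\psi(x)=D_{x^k}U_k\cdots D_{x^1}U_1\psi_0,\qquad \Phi(x)=\langle\psi_0,\psi(x)\rangle,$$
where $D_y$ is the diagonal matrix with diagonal $y$. A quantum algorithm can prepare $\psi(x)$ with $k$ queries, and so can accept with probability $\Phi(x)^2$.

Let $\omega$ be the uniform probability measure on the sphere $S^{N-1}$, and put $\gamma=e^{-24}$. A *subcube of codimension $m$* is a set of inputs obtained by fixing $m$ bits. We show that on every subcube of small codimension, $\psi(x)$ is an approximate spherical design of degree proportional to $N$.

**Theorem 9.** There are absolute constants $\eta_0>0$ and $N_0$ with the following property. Let $N\ge N_0$, $k\ge128$ and
$$\eta=\min\{\eta_0,\;N^{-128/k}\}.$$
Then there are $U_1,\dots,U_k\in SO(N)$ such that
$$\Big|\,\mathbb E_{x\in B}P(\psi(x))-\int P\,d\omega\,\Big|\le\frac6N\int P\,d\omega$$
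for every subcube $B$ of codimension at most $\eta kN$, and for every polynomial $P$ of degree at most $\gamma N$ that is nonnegative on the sphere.

### 3.1 Standard facts

Assume $N\ge3$. Let $\mathcal P_t$ be the space of real homogeneous polynomials of degree $t$ in $z_1,\dots,z_N$. Give it the inner product obtained by identifying it with the symmetric tensors in $(\mathbb R^N)^{\otimes t}$. Distinct monomials are orthogonal. The group $O(N)$ acts isometrically by $\pi(U)h=h\circ U^{-1}$, which is $U^{\otimes t}$ on tensors.

Let $\mathcal H_t\subseteq\mathcal P_t$ be the invariant subspace of harmonic polynomials, and let $d_t=\dim\mathcal H_t$.

**Spherical harmonics** [DX, Ch. 1].

- Each $\mathcal H_t$ is irreducible under $SO(N)$.
- The spaces $\mathcal H_t$ are mutually orthogonal in $L_2(\omega)$.
- On the sphere, every polynomial of degree at most $r$ is a sum of elements of $\mathcal H_0,\dots,\mathcal H_r$.

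By irreducibility, the tensor and $L_2(\omega)$ inner products are proportional on $\mathcal H_t$. Rescale the inner product on $\mathcal P_t$ so that they agree there.

For a unit vector $\psi$, let $\kappa_\psi\in\mathcal H_t$ be the zonal harmonic, defined by $\langle h,\kappa_\psi\rangle=h(\psi)$ for all $h\in\mathcal H_t$. It satisfies
$$\|\kappa_\psi\|^2=d_t,\qquad \pi(U)\kappa_\psi=\kappa_{U\psi}\quad\text{for }U\in O(N).$$
Multilinear monomials are harmonic. So for $1\le t\le N$,
$$(N/t)^t\le\binom Nt\le d_t\le\binom{N+t-1}t\le(2eN/t)^t. \tag{5}$$

**Concentration on $SO(N)$** (Gromov–Milman; see [Mec, Ch. 5]). Suppose that a smooth function $G:SO(N)\to\mathbb R$ has gradient at most $L$ in the Hilbert–Schmidt Riemannian metric. Then for Haar-distributed $U$ and $u>0$,
$$\Pr[G(U)>\mathbb EG+u]\le\exp(-cNu^2/L^2). \tag{6}$$

### 3.2 One layer contracts each harmonic

For $J\subseteq[N]$, let $\Pi_J$ be the average of $\pi(D_y)$ over all sign vectors $y$ that equal $1$ outside $J$. It preserves $\mathcal H_t$. On $\mathcal P_t$, it is the orthogonal projection onto the span of the monomials whose exponents in $J$ are all even.

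**Lemma 10.** There is an absolute constant $c_1>0$ with the following property. Let $0<\rho\le\frac12$, $1\le t\le\rho^4N$ and $N-|J|\le\rho^2N$. Then for every fixed $m\in\mathcal H_t$ and Haar-distributed $U\in SO(N)$,
$$\Pr\Big[\|\Pi_J\pi(U)m\|>(e^3\rho)^t\|m\|\Big]\le\exp(-c_1\rho^4N).$$

*Proof.* We may assume that $\|m\|=1$. For a monomial $z^\alpha$, let $o(\alpha)$ be the number of $i\in J$ for which $\alpha_i$ is odd. Define an invertible operator $\Lambda$ on $\mathcal P_t$ by
$$\Lambda z^\alpha=\rho^{o(\alpha)}z^\alpha .$$
Then $\|\Pi_Jh\|\le\|\Lambda h\|$ for all $h$. So it suffices to bound the smooth function
$$G(U)=\ln\|\Lambda\pi(U)m\|.$$

*The mean of $G$.* The second-moment operator of $\pi(U)m$ is symmetric, has trace $1$, and commutes with $SO(N)$. By irreducibility, it is $1/d_t$ times the identity on $\mathcal H_t$. Hence
$$\mathbb E\|\Lambda\pi(U)m\|^2\le\frac{\operatorname{tr}\Lambda^2}{d_t},$$
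where the trace is over all of $\mathcal P_t$.

This trace is the coefficient of $s^t$ in
$$\Big(\frac{1+s}{1-s^2}\Big)^{N-|J|}\Big(\frac{1+\rho^2s}{1-s^2}\Big)^{|J|}.$$
The series has nonnegative coefficients. For $0<s\le\frac12$, its value is at most $\exp(2\rho^2Ns+2Ns^2)$.

Take $s=t/(\rho^2N)$. Then $s\le\rho^2\le\frac14$ and $Ns^2\le t$. Therefore
$$\operatorname{tr}\Lambda^2\le e^{4t}(\rho^2N/t)^t.$$
By (5) and Jensen's inequality,
$$\mathbb EG\le t\ln(e^2\rho). \tag{7}$$

*The gradient of $G$.* We use a conjugation estimate of Combes–Thomas type. For a skew-symmetric matrix $\Omega$, let
$$\mathcal L=\frac{d}{d\tau}\pi(e^{\tau\Omega})\Big|_{\tau=0}.$$
On tensors, $\mathcal L$ is a sum of $t$ copies of $\Omega$, one acting on each factor. So $\|\mathcal L\|\le t\|\Omega\|_{\mathrm{HS}}$.

On polynomials, $\mathcal L=-\sum_{a,b}\Omega_{ab}z_b\partial_a$. Each term changes at most two exponents of a monomial, so it changes $o(\alpha)$ by at most $2$.

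Let $E_j$ be the projection onto the span of the monomials with $o(\alpha)=j$, and put $\mathcal L_r=\sum_jE_{j+r}\mathcal LE_j$. The summands have mutually orthogonal domains and mutually orthogonal ranges, so $\|\mathcal L_r\|\le\|\mathcal L\|$. Thus
$$\|\Lambda\mathcal L\Lambda^{-1}\|=\Big\|\sum_{r=-2}^2\rho^r\mathcal L_r\Big\|\le\frac{2t}{\rho^2}\|\Omega\|_{\mathrm{HS}} .$$
With $h=\pi(U)m$, it follows that
$$\Big|\frac d{d\tau}G(e^{\tau\Omega}U)\Big|_{\tau=0}\Big|\le\frac{\|\Lambda\mathcal Lh\|}{\|\Lambda h\|}\le\frac{2t}{\rho^2}\|\Omega\|_{\mathrm{HS}} .$$
So $G$ has gradient at most $2t/\rho^2$. Apply (6) with $u=t$, and use (7). ∎

### 3.3 Proof of Theorem 9

Choose $\eta_0\le e^{-48}$ so small that
$$\eta\ln(2e/\eta)\le c_1\sqrt\eta/8\qquad\text{for all }0<\eta\le\eta_0 .$$
Take $N_0\ge1/\eta_0$. Since $k\ge128$, this ensures that $\eta\ge1/N$. Choose $U_1,\dots,U_k$ independently from Haar measure.

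**One subcube and one degree.** Fix a subcube $B$ of codimension at most $\eta kN$, and a degree $1\le t\le\gamma N$. Let $J_j\subseteq[N]$ be the set of free coordinates in layer $j$. Call the layer *light* if $N-|J_j|\le2\eta N$. At least $k/2$ layers are light.

Let $\psi_j(x)$ be the state after $j$ layers, and put
$$m_j=\mathbb E_{x\in B}\,\kappa_{\psi_j(x)}\in\mathcal H_t .$$
Then $\|m_0\|=\sqrt{d_t}$. The layers of a uniform $x\in B$ are independent, so
$$m_j=\pi(D_{b^j})\,\Pi_{J_j}\,\pi(U_j)\,m_{j-1}.$$
Here $b^j$ has the prescribed signs on the fixed coordinates and equals $1$ on $J_j$. In particular,
$$\|m_j\|=\|\Pi_{J_j}\pi(U_j)m_{j-1}\|\le\|m_{j-1}\|.$$

Put
$$\rho_t=\max\{\eta^{1/8},(t/N)^{1/4}\}\le e^{-6}.$$
Then $t\le\rho_t^4N$, $2\eta\le\rho_t^2$ and $\rho_t^4\ge\sqrt\eta$. Say that a light layer *fails* if
$$\|m_j\|>(e^3\rho_t)^t\|m_{j-1}\|.$$

The vector $m_{j-1}$ depends only on $U_1,\dots,U_{j-1}$. Conditioned on these matrices, Lemma 10 shows that layer $j$ fails with probability at most $\exp(-c_1\sqrt\eta N)$. By successive conditioning, at least $k/4$ light layers fail with probability at most
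$$2^k\exp(-c_1\sqrt\eta\,Nk/4).$$

**All subcubes and degrees.** The number of subcubes is at most
$$\sum_{j\le\eta kN}\binom{kN}j2^j\le(2e/\eta)^{\eta kN},$$
and there are at most $N$ degrees. So the probability that some pair $(B,t)$ has at least $k/4$ failing layers is at most
$$N2^k\exp(-c_1\sqrt\eta\,Nk/8)\le\big(2Ne^{-c_1\sqrt N/8}\big)^k.$$
This is less than $1$ when $N_0$ is large. Fix matrices for which there is no such pair.

For every $(B,t)$, at least $k/4$ light layers now do not fail. We have $e^3\rho_t\le\rho_t^{1/2}$, and
$$\rho_t^{k/8}=\max\{\eta^{k/64},(t/N)^{k/32}\}\le(t/N)^2 .$$
Therefore
$$\|m_k\|\le\sqrt{d_t}\;\rho_t^{tk/8}\le\sqrt{d_t}\,(t/N)^{2t}. \tag{8}$$

**Nonnegative polynomials.** On the sphere, write $P=\sum_{t\le\gamma N}P_t$ with $P_t\in\mathcal H_t$. Then $P_0=\int P\,d\omega$, and
$$P_t=\int P(\psi)\,\kappa_\psi\,d\omega(\psi).$$
Since $P\ge0$, this gives $\|P_t\|\le\sqrt{d_t}\,P_0$. Also $\mathbb E_{x\in B}P_t(\psi(x))=\langle P_t,m_k\rangle$. By (8) and (5),
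$$\begin{aligned}
\big|\mathbb E_{x\in B}P(\psi(x))-P_0\big|
&\le P_0\sum_{1\le t\le\gamma N}\Big(\frac{2et}N\Big)^t\\
&\le\frac{2eP_0}N\sum_{t\ge1}t(2e\gamma)^{t-1}\le\frac{6P_0}N .
\end{aligned}$$
This proves Theorem 9. ∎

### 3.4 The hard function

Take the matrices given by Theorem 9, and put $a=\gamma/50$. Define
$$F(x)=\begin{cases}1&\text{if }\Phi(x)^2\ge a,\\0&\text{if }\Phi(x)^2\le a/2,\end{cases}$$
and leave $F$ undefined otherwise. The gap is an absolute constant. Repeating the $k$-query algorithm therefore gives
$$Q(F)\le Lk \tag{9}$$
for an absolute integer $L$.

For the classical bound, let $\ell=\lfloor\gamma N/2\rfloor$. Increasing $N_0$ if necessary, assume that $\ell\ge\gamma N/4$. The standard formula for moments on the sphere gives
$$I_\ell:=\int\langle\psi_0,\psi\rangle^{2\ell}d\omega=\prod_{j=0}^{\ell-1}\frac{2j+1}{N+2j}\ge\frac{\ell!}{(2N)^\ell}\ge\Big(\frac{\ell}{2eN}\Big)^\ell\ge(2a)^\ell .$$
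Define two nonnegative functions on the cube:
$$g_0=\mathbf 1[\Phi^2\le a/2],\qquad g_1=\frac{\Phi^{2\ell}}{I_\ell}\,\mathbf 1[\Phi^2\ge a].$$

Let $B$ be any subcube of codimension at most $\eta kN$, possibly the whole cube. Theorem 9 with $P=\langle\psi_0,\cdot\rangle^2$ gives $\mathbb E_B\Phi^2\le2/N$. By Markov's inequality,
$$|\mathbb E_B\,g_0-1|\le\frac4{aN}.$$
Theorem 9 with $P=\langle\psi_0,\cdot\rangle^{2\ell}$ gives
$$|\mathbb E_B\,g_1-1|\le\frac6N+\frac{a^\ell}{I_\ell}\le\frac6N+2^{-\ell}.$$

For $b\in\{0,1\}$, let $\mu_b$ be the probability distribution proportional to $g_b$. It is supported on $F^{-1}(b)$. The last two estimates show that, uniformly over all such $B$,
$$\mu_b(B)=\big(1+O(1/N)\big)\,2^{-\operatorname{codim}B}.$$

The accepting leaves of a decision tree of depth at most $\eta kN$ are disjoint subcubes of this kind. So the tree's acceptance probabilities under $\mu_0$ and $\mu_1$ differ by $O(1/N)$. By averaging, the same holds for randomized algorithms. For an algorithm that computes $F$, they differ by at least $1/3$. Hence, for a sufficiently large absolute $N_0$,
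$$R(F)>\eta kN. \tag{10}$$

**Choice of parameters.** Let $C=256L$, and let $n_0$ be a large absolute constant. If $q\le C$ or $n\le n_0$, the function that returns the first input bit proves Theorem 2, provided that $c\le1/n_0$.

Otherwise set
$$k=\min\{\lfloor q/L\rfloor,\lceil\ln n\rceil\},\qquad N=\lfloor n/k\rfloor .$$
Then $k\ge128$, $N\ge N_0$ and $n/2\le kN\le n$. Regard $F$ as a function of $n$ bits by ignoring the extra ones. By (9), $Q(F)\le q$. Moreover,
$$N^{-128/k}\ge n^{-128/k}\ge\min\{n^{-C/q},e^{-128}\}.$$
So (10) gives
$$R(F)\ge\tfrac12\min\{\eta_0,e^{-128}\}\;n^{1-C/q}.$$
This proves Theorem 2. ∎

## 4. The corollaries

*Proof of Corollary 3.* Theorem 2 with $q=\lceil\ln n\rceil$ gives a function with $R(F)\ge ce^{-C}n$ and $\widetilde{\deg}(F)\le2Q(F)=O(\log n)$.

Conversely, suppose that $R(F)\ge\beta n$, and let $d=\widetilde{\deg}(F)$. Apply Theorem 1 with $\varepsilon=1/7$ to an approximating polynomial, and compare the estimate with $1/2$. This computes $F$, so $\beta n\le C'n^{1-1/d}$ for an absolute constant $C'$. Hence
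$$2Q(F)\ge d\ge\frac{\ln n}{\ln(C'/\beta)}.\qquad∎$$

*Proof of Corollary 4.* Let $\mathrm{IP}_b$ be the inner product modulo 2 on $b$ bits per party. We use two known results, in the form stated in [SSW, §1.4]. For every partial $F$ on $n$ bits, and for $b$ a sufficiently large constant multiple of $\log n$:

- $Q^{\mathrm{cc}}(F\circ\mathrm{IP}_b)=O(Q(F)\log n)$, by [BCW];
- $R^{\mathrm{cc}}(F\circ\mathrm{IP}_b)=\Omega(R(F)\log n)$, by [CFKMP].

Take $F$ with $Q(F)=O(\log n)$ and $R(F)=\Omega(n)$, and let $M=bn$. ∎

**What remains open.** Theorems 1 and 2 show that the largest $R(F)$ with $Q(F)\le q$ lies between $c\,n^{1-C/q}$ and $C\,n^{1-1/(2q)}$. They do not determine the constant in the exponent when $q$ grows. Also, our matrices are random, so we do not prove the separation for Forrelation with Hadamard matrices.

## References

- [AA] S. Aaronson, A. Ambainis. Forrelation: a problem that optimally separates quantum from classical computing. STOC 2015; SIAM J. Comput., 2018. arXiv:1411.5729.
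- [AABCD] S. Aaronson, A. Ambainis, A. Bogdanov, T. M. Cheung, K. Dinesh. On quantum versus classical query complexity. ECCC TR21-115, 2021.
- [AAIKS] S. Aaronson, A. Ambainis, J. Iraids, M. Kokainis, J. Smotrovs. Polynomials, quantum query complexity, and Grothendieck's inequality. CCC 2016.
- [ABP] S. Arunachalam, J. Briët, C. Palazuelos. Quantum query algorithms are completely bounded forms. SIAM J. Comput., 2019.
- [AdW] A. Ambainis, R. de Wolf. How low can approximate degree and quantum query complexity be for total Boolean functions? CCC 2013.
- [BBCMW] R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. J. ACM, 2001.
- [BCW] H. Buhrman, R. Cleve, A. Wigderson. Quantum vs. classical communication and computation. STOC 1998.
- [BFNR] H. Buhrman, L. Fortnow, I. Newman, H. Röhrig. Quantum property testing. SODA 2003.
- [BGGS] S. Bravyi, D. Gosset, D. Grier, L. Schaeffer. Classical algorithms for Forrelation. arXiv:2102.06963.
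- [BS] N. Bansal, M. Sinha. $k$-Forrelation optimally separates quantum and classical query complexity. STOC 2021. arXiv:2008.07003.
- [CFKMP] A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, T. Pitassi. Query-to-communication lifting for BPP using inner product. ICALP 2019.
- [DMW] S. S. Dey, M. Molinaro, G. Wang. Solving sparse principal component analysis with global support. arXiv:2010.11152.
- [DX] F. Dai, Y. Xu. *Approximation Theory and Harmonic Analysis on Spheres and Balls.* Springer, 2013.
- [HLYZ] Y. Huang, L. Li, Z. Ye, S. Zheng. Optimal separations between randomized and quantum query complexity under permutation symmetry. arXiv:2611.08919.
- [Mec] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups.* Cambridge University Press, 2019.
- [OD] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
- [OZ] R. O'Donnell, Y. Zhao. Polynomial bounds for decoupling, with applications. CCC 2016.
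- [SSW] A. A. Sherstov, A. A. Storozhenko, P. Wu. An optimal separation of randomized and quantum query complexity. STOC 2021. arXiv:2008.10223.
- [Tal] A. Tal. Towards optimal separations between quantum and randomized query complexities. FOCS 2020.
- [Ye] Z. Ye. Separations between randomized and exact quantum query complexity for Boolean functions. arXiv:2611.21189.
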